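\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,tikz-cd}
\usepackage[headings]{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\m}{\mathfrak m}
\newcommand{\uu}{\mathfrak u}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
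\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\et}{\textit{\'et}}

\title{Base change and finiteness theorems for tame cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the tame cohomology of $\Spa(X,S)$ with $p$-torsion coefficients, where the prime~$p$ need not be invertible on~$S$. On a site that computes tame cohomology and has all \'etale morphisms as objects, we prove the smooth base change theorem and the proper base change theorem for arbitrary changes of base. Using them we show that higher direct images preserve constructibility for schemes of finite type over a field or an excellent Dedekind ring. In particular, the tame cohomology groups of arithmetic schemes and of varieties over separably closed valued fields are finite. Resolution of singularities is not assumed.
\end{abstract}

\maketitle

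\section{Introduction}

Tame cohomology was introduced by H\"ubner \cite{HueAd} and by H\"ubner and Schmidt \cite{HS} as a substitute for \'etale cohomology when the order of the coefficients is not invertible. For a scheme~$X$ over a base~$S$ it is the cohomology of the tame site of the discretely ringed adic space $\Spa(X,S)$. The hope is that the main theorems of \cite{SGA4} remain true for it at the residue characteristic~$p$. In \cite{HueCurves} H\"ubner names smooth base change, purity, and homotopy invariance as properties to be expected, and she proves purity and Poincar\'e duality for curves. In higher dimension, purity and homotopy invariance are obtained in \cite{HueAd}, \cite{HS}, and \cite{Kou} under the assumption of resolution of singularities. The subject of this article is base change, together with the finiteness theorems that rest on it.

There is an obstacle to even stating these theorems. Let $f$ be an Artin--Schreier covering of the affine line over an algebraically closed field~$k$ of characteristic~$p$. On the tame site $\Spa(\A^1_k,k)_t$ the stalk of $f_*\F_p$ at the valuation at infinity is~$\F_p$. The base change of~$f$ along itself is split, and its direct image has stalks $(\F_p)^p$. As $f$ is both proper and smooth, neither base change theorem holds on this site. H\"ubner observes this cancellation of wild ramification in \cite{HuePBC}. Accordingly, her proper base change theorem (loc.\ cit., Theorem~1.1) concerns only base change along locally closed immersions.

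The obstacle disappears if tameness is imposed on the coverings but not on the objects. For $\cX=\Spa(X,S)$ let $\cX_\tau$ be the site of all \'etale morphisms $\cU\to\cX$, where a surjective family is a covering if every valuation of residue characteristic~$p$ has a tamely ramified preimage. For $S$ over $\Z_{(p)}$ this is the auxiliary site $\cX_{\mathrm{Nis},t}$ of \cite{HS}, Definition~14.1. A closely related site of pairs of schemes is studied in \cite{MRS}. Every $p$-torsion sheaf on~$\cX_t$ extends to~$\cX_\tau$ with the same cohomology (Proposition~\ref{comparison}). From now on, sheaves and direct images refer to the $\tau$-sites, and all schemes are quasi-compact and separated. Our first two results require no assumption on the characteristic.

\begin{theorem}[Proper base change]\label{thmA}
Let $f:X\to Y$ be a proper morphism of $S$-schemes and $g:(Y',S')\to(Y,S)$ any morphism of pairs. Set $X'=X\times_YY'$ and consider the square
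\[
\begin{tikzcd}
\Spa(X',S') \ar[r,"g'"]\ar[d,"f'"'] & \Spa(X,S)\ar[d,"f"]\\
\Spa(Y',S') \ar[r,"g"] & \Spa(Y,S).
\end{tikzcd}
\]
For every $p$-torsion sheaf~$\cF$ on $\Spa(X,S)$ the map $g^*Rf_*\cF\to Rf'_*g'^*\cF$ is an isomorphism. If $f$ is of finite presentation and $\cF$ is constructible, then all $R^qf_*\cF$ are constructible.
\end{theorem}

\begin{theorem}[Smooth base change]\label{thmB}
Let $f:X\to Y$ be a smooth morphism and $g:Y'\to Y$ an arbitrary morphism of $S$-schemes. Form the above square with $S'=S$. For every $p$-torsion sheaf~$\cF$ on $\Spa(Y',S)$ the map $f^*Rg_*\cF\to Rg'_*f'^*\cF$ is an isomorphism.
\end{theorem}

Here constructible means finitely presented (see Section~\ref{constr-sec}). Constructible \'etale $p$-torsion sheaves on~$X$ provide examples, however wildly they ramify. Our third result is the analogue of Deligne's finiteness theorem \cite{Del}.

\begin{theorem}[Finiteness]\label{thmC}
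Let $f:X\to Y$ be a morphism of schemes of finite type over a field or an excellent Dedekind ring, and let $Y\to S$ be any morphism. If $\cF$ is a constructible $p$-torsion sheaf on $\Spa(X,S)$, then all $R^qf_*\cF$ are constructible on $\Spa(Y,S)$.
\end{theorem}

For the usual tame site we obtain the following consequences.

\begin{corollary}\label{corD}
Let $\cF$ be a constructible \'etale sheaf of finite abelian groups on~$X$.
\begin{enumerate}
\item[(i)] Let $X$ be of finite type over a separably closed field~$K$ and let $V$ be any valuation ring of~$K$. Then the groups $H^q(\Spa(X,V)_t,\cF)$ are finite and invariant under extensions of separably closed valued fields.
\item[(ii)] If $X$ is of finite type over~$\Z$, then the groups $H^q(\Spa(X,\Z)_t,\cF)$ are finite.
\end{enumerate}
\end{corollary}

The main difficulty is that semistable reduction of curves requires wild extensions, for which tame cohomology does not satisfy descent. We replace descent by P.\,A.~Smith's theory of $p$-group actions (see \cite{Bre}, Chapter~III), applied to wild inertia groups. The outcome is a d\'evissage (Proposition~\ref{devissage}) that reduces statements about all constructible sheaves to statements about constant sheaves on a \emph{cofinal} family of finite covers. Section~\ref{models-sec} computes cohomology through models, following \cite{Tem11}, \cite{HuePBC}, and \cite{MRS}. The three theorems are then proved in Sections~\ref{proper-sec}, \ref{smooth-sec}, and~\ref{finite-sec}. The reduction of proper base change to the projective line is classical, and the local-to-global argument in Section~\ref{smooth-sec} is Deligne's \cite{Del}. Our use of valuation rings and ultraproducts is modelled on \cite{BM} and \cite{HaSch}.

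\section{Preliminaries}

We fix a prime~$p$ and write $\Lambda=\F_p$. A sheaf is $p$-torsion if its sections are locally killed by powers of~$p$. By filtered colimits and extensions our assertions reduce to $\Lambda$-modules, and we make this reduction without comment. Cones of maps between derived functors are formed on the level of complexes.

A pair $(X,S)$ is a morphism of schemes $X\to S$. The points of $\Spa(X,S)$ are the pairs $(x,V)$, where $x\in X$ (the support) and $V$ is a valuation ring of $k(x)$ with center on~$S$. A \emph{nodal curve} is a flat morphism of finite presentation whose geometric fibers are curves with at worst ordinary double points.

\subsection{The site and its points}

\begin{definition}
A valued field $(K,V)$ is a \emph{test field} if either $p\in\m_V$ and $(K,V)$ is henselian without nontrivial tamely ramified extensions, or $p\notin\m_V$ and $K$ is separably closed. A \emph{test point} of $\cX=\Spa(X,S)$ is a morphism $\xi:\Spa(K,V)\to\cX$ from a test field. It is a \emph{$p$-point} if $p\in\m_V$. The site~$\cX_\tau$ consists of all \'etale morphisms $\cU\to\cX$, and a family $(\cU_i\to\cU)$ is a covering if every test point of~$\cU$ lifts to some~$\cU_i$.
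\end{definition}

This agrees with the description in the introduction. We often write $\xi=(K,V)$, and we do not require $K$ to be algebraic over the residue field of the support. The absolute Galois group of a test field is a pro-$p$ group. Algebraic extensions and relatively separably closed subfields of test fields are test fields.

We call an object of~$\cX_\tau$ \emph{basic} if it is a quasi-compact open subspace of $\Spa(U,S)$ with $U\to X$ \'etale. Every object has an open covering by basic ones. Let $\cU(\xi)$ be the set of lifts of~$\xi$ to~$\cU$. The functors $\cU\mapsto\cU(\xi)$ form a conservative family of points of the topos. We denote the stalks by~$\cF_\xi$.

Let $\xi_i=(K_i,V_i)$ be a family of test points and $\uu$ an ultrafilter on the index set. The ultraproduct $\prod_\uu(K_i,V_i)$ is a test field. Indeed, the conditions are of first order, since a strictly henselian valued field of residue characteristic~$p$ is tamely closed if and only if its value group is divisible by all primes $\ell\neq p$. As $X$ and $S$ are quasi-compact, we obtain a test point~$\xi$, the \emph{ultraproduct} of the~$\xi_i$. A basic object~$\cU$ is given by finitely many equations and inequalities, so by \L o\'s's theorem
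\begin{equation}\label{los}
\cU(\xi)=\prod\nolimits_\uu\cU(\xi_i).
\end{equation}
If the index set is directed, we always choose $\uu$ to contain the sets $\{i\ge i_0\}$.

\begin{lemma}\label{continuity}
Every covering of a basic object has a finite subcovering, and cohomology commutes with filtered colimits of sheaves. If $(X,S)$ is a cofiltered limit of pairs $(X_\lambda,S_\lambda)$ with affine transition maps, then the site of basic objects over $\Spa(X,S)$ is the colimit of those over the $\Spa(X_\lambda,S_\lambda)$. In particular,
\[
H^q(\Spa(X,S),\cF)=\colim H^q(\Spa(X_\lambda,S_\lambda),\cF)
\]
for every sheaf~$\cF$ defined at a finite level.
\end{lemma}

\begin{proof}
Suppose that a covering by basic objects has no finite subcovering. For each finite subfamily choose a test point that does not lift to it. By (\ref{los}) their ultraproduct lifts to no member of the covering, which is absurd.

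\'Etale schemes, their morphisms, and the inequalities defining a quasi-compact open descend to a finite level. Suppose that a finite family at a finite level becomes a covering in the limit. (This includes the statement that one quasi-compact open is contained in another.) If it were a covering at no finite level, an ultraproduct of non-lifting test points would be a non-lifting test point of the limit. The statements on cohomology now follow from \cite{SGA4}, Expos\'e~VI, 5.3 and~8.7.
\end{proof}

For transition maps that are not affine we use the following substitute.

\begin{lemma}\label{limit}
Let $(X_\lambda)$ be a cofiltered system of $S$-schemes and $\cG_\lambda\to\cG'_\lambda$ a morphism of direct systems of sheaves on the spaces $\Spa(X_\lambda,S)$. Suppose that it induces an isomorphism on the colimit of stalks at every compatible system of test points. Then it induces an isomorphism on $\colim H^q(\Spa(X_\lambda,S),-)$. The same holds for the \'etale sites of the~$X_\lambda$ and geometric points.
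\end{lemma}

\begin{proof}
Passing to kernels and cokernels we may assume $\cG'_\lambda=0$. A cohomology class of~$\cG_\lambda$ comes from a subsheaf generated by finitely many sections over basic objects. So it suffices to show that such a section~$s$ dies in some~$\cG_\mu$. Otherwise choose for each $\mu\geq\lambda$ a point~$\xi_\mu$ at which $s$ is nonzero in~$\cG_\mu$. Their ultraproduct is a compatible system of points. By assumption $s$ vanishes in some~$\cG_\nu$ on a basic neighborhood of it. By (\ref{los}) almost all $\xi_\mu$ lift to this neighborhood, a contradiction. The \'etale case is identical.
\end{proof}

\subsection{Local spaces}

Let $A$ be a henselian local ring, $V$ a strictly henselian valuation ring of its residue field~$E$, and $A^+\subseteq A$ the preimage of~$V$. Such a pair $(A,A^+)$ is called \emph{strongly henselian}. The ring~$A^+$ is strictly henselian, and $A$ is its localization at $A^+\smallsetminus\m_A$. Let $\widetilde E$ be the tame closure of~$E$ if $p\in\m_V$ and the separable closure otherwise. It defines a test point~$\xi$. Set $\Gamma=\Gal(\widetilde E|E)$. If $p\in\m_V$, the order of~$\Gamma$ is prime to~$p$.

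\begin{lemma}\label{local}
For every sheaf~$\cF$ we have $H^q(\Spa(A,A^+),\cF)=H^q(\Gamma,\cF_\xi)$.
\end{lemma}

\begin{proof}
If $\widetilde E=E$, every object to which $\xi$ lifts has a section through this lift, by Hensel's lemma and because the closed point has no proper open neighborhood. So the global section functor is the stalk at~$\xi$. In general the finite Galois subextensions of $\widetilde E|E$ define Galois covers of $\Spa(A,A^+)$, and these are $\tau$-coverings. Indeed, if $p\notin\m_V$, there are no $p$-points. If $p\in\m_V$, the covers are obtained by extracting roots of order prime to~$p$ of units, and every test field over~$A^+$ contains such roots. We conclude by the Hochschild--Serre spectral sequence and Lemma~\ref{continuity}.
\end{proof}

Let $\xi=(K,V)$ be a test point of $\Spa(Y,S)$ with support~$y$. The limit of its neighborhoods is $\Spa(A,A^+)$, where $A$ is the henselian local ind-\'etale extension of $\cO_{Y,y}$ whose residue field~$K_0$ is the separable closure of $k(y)$ in~$K$, and $A^+$ is the preimage of $V\cap K_0$. We call $(A,A^+)$ the \emph{localization} at~$\xi$. For $f:X\to Y$ Lemma~\ref{continuity} gives
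\begin{equation}\label{stalk}
(R^qf_*\cF)_\xi=H^q(\Spa(X_A,A^+),\cF).
\end{equation}

\begin{proposition}\label{comparison}
For a $p$-torsion sheaf~$\cF$ on~$\cX_\tau$ we have $H^q(\cX_\tau,\cF)=H^q(\cX_t,\cF|_{\cX_t})$. Every sheaf on~$\cX_t$ is the restriction of its pullback to~$\cX_\tau$.
\end{proposition}

\begin{proof}
Tame coverings are $\tau$-coverings, so we have a morphism of sites $\cX_\tau\to\cX_t$. The stalks of its higher direct images are cohomology groups of tame henselizations. For these the group~$\Gamma$ of Lemma~\ref{local} is trivial or pro-$\ell$ with $\ell\ne p$. It acts trivially on the stalks of a sheaf pulled back from~$\cX_t$. Both assertions follow.
\end{proof}

\begin{lemma}\label{finite}
Let $\pi:X'\to X$ be finite. Then $R^q\pi_*=0$ for $q>0$, and for $\xi=(K,V)$
\[
(\pi_*\cF)_\xi=\bigoplus_{x'\in X'\times_X\Spec K}\cF_{(k(x'),V_{x'})},
\]
where $V_{x'}$ is the unique extension of~$V$. In particular, $\pi_*$ commutes with every base change.
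\end{lemma}

\begin{proof}
The scheme $X'_A$ is a finite disjoint union of spectra of henselian local rings~$A_i$. The integral closure of~$A^+$ in~$A_i$ contains $\m_{A_i}$, the radical of $\m_AA_i$. So it is the preimage of the valuation ring of the residue field, which is a test field. Now (\ref{stalk}) and Lemma~\ref{local} give the result for $K=K_0$. As $K_0$ is separably closed in~$K$, passing to~$K$ changes neither the set of points of the fiber nor the stalks at them.
\end{proof}

Together with Lemma~\ref{continuity} this shows that purely inseparable extensions of a ground field do not change cohomology. We also record a fact on valuation rings.

\begin{lemma}\label{gauss}
Let $W$ be a henselian valuation ring. Let $W'$ be a henselian local ind-\'etale extension of the local ring of a smooth $W$-curve at a generic point of its closed fiber. Then $W'$ is a valuation ring with the same value group as~$W$. If the residue field of~$W$ is separably closed in that of~$W'$, then $\Frac W$ is separably closed in $\Frac W'$.
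\end{lemma}

\begin{proof}
The ring $W'$ is ind-\'etale over the Gauss valuation ring of $W[t]$, whence the first assertion. Let $L$ be a finite separable extension of $\Frac W$ with valuation ring~$W_1$. The ring $W'\otimes_WW_1$ is ind-smooth over~$W_1$, hence normal. It is integral over~$W'$, and by assumption its closed fiber has one point. So it is a normal local ring, and $L\otimes_{\Frac W}\Frac W'$ is a field.
\end{proof}

\section{Constructible sheaves}\label{constr-sec}

\subsection{A criterion}

\begin{definition}
A $p$-torsion sheaf on~$\cX_\tau$ is \emph{constructible} if it is the cokernel of a map $\Z/p^n[\cU_1]\to\Z/p^n[\cU_0]$ of free sheaves on basic objects, for some~$n$.
\end{definition}

Every $p$-torsion sheaf is a filtered colimit of constructible ones. If $\cF$ is constructible, $\Hom(\cF,-)$ commutes with filtered colimits. In the situation of Lemma~\ref{continuity}, constructible sheaves and their morphisms descend to a finite level. The next lemma is in the spirit of Makkai's theorem \cite{Mak}.

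\begin{lemma}\label{criterion}
A sheaf~$\cF$ of $\Z/p^n$-modules is constructible if and only if the natural map $\cF_\xi\to\prod_\uu\cF_{\xi_i}$ is bijective for every ultraproduct~$\xi$ of test points~$\xi_i$.
\end{lemma}

\begin{proof}
The map is defined by means of (\ref{los}). The condition is stable under kernels, cokernels, and extensions. It holds for $\Z/p^n[\cU]$ with $\cU$ basic, because the sets $\cU(\xi_i)$ have bounded cardinality. So it is necessary.

Conversely, suppose that $\cF$ satisfies the condition but is not generated by finitely many sections over basic objects. For each finite set~$\sigma$ of sections choose a test point~$\xi_\sigma$ and an element $e_\sigma\in\cF_{\xi_\sigma}$ outside the stalk of the subsheaf generated by~$\sigma$. The family $(e_\sigma)$ comes from~$\cF_\xi$. Hence there is one section~$s$ such that almost all~$e_\sigma$ are germs of~$s$. This is impossible once $s\in\sigma$. So $\cF$ is a quotient of some $\Z/p^n[\cU_0]$, and the same argument applies to the kernel.
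\end{proof}

It follows that constructible sheaves are stable under kernels, cokernels, extensions, pullbacks, and extension by zero from quasi-compact opens. By Lemma~\ref{finite} they are stable under direct images by finite morphisms of finite presentation. An \'etale sheaf~$\cF$ on the scheme~$X$ defines an \'etale sheaf on~$\cX$, and hence a $\tau$-sheaf. Its stalk at $(K,V)$ is $\cF(K)$. If $\cF$ is constructible and $p$-torsion, it is represented by finite \'etale schemes on the strata of a stratification, so the $\tau$-sheaf is constructible as well.

\subsection{D\'evissage}

For morphisms $z_1,\dots,z_n:X\to\P^1$ we consider the closed subset
\[
Z=Z(z_1,\dots,z_n)=\{|z_1|<1,\dots,|z_n|<1\}\subseteq\Spa(X,S).
\]
Its complement is quasi-compact, so the quotient~$\Lambda_Z$ of~$\Lambda$ with support~$Z$ is constructible. We use the same notation on every scheme over~$X$.

\begin{definition}
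A \emph{bounded invariant} on~$\cX$ is a rule~$T$ assigning to each constructible $\Lambda$-module an object of a fixed triangulated category, with the following properties. It preserves isomorphism classes and direct sums. The terms of a short exact sequence are sent to the terms of a distinguished triangle. Finally, there is an integer~$N$ such that $\Hom(T(\cF),T(\cG)[-n])=0$ for all $\cF$, $\cG$ and all $n>N$.
\end{definition}

The last property is used as follows: if $T(\cF)$ is a direct summand of $T(\cG)[n]$ with $|n|>N$, then $T(\cF)=0$.

\begin{proposition}\label{devissage}
Let $X$ be an integral noetherian scheme with function field~$E$ and let $T$ be a bounded invariant on $\Spa(X,S)$. Assume:
\begin{enumerate}
\item[(a)] $T(\cF)=0$ whenever $\cF$ restricts to zero on $\Spa(E,S)$.
\item[(b)] For every finite separable extension $L|E$ and all $z_1,\dots,z_n\in L$ there are a finite normal extension $L'|E$ containing~$L$ and a constructible sheaf~$\cG$ with $T(\cG)=0$ whose restriction to $\Spa(E,S)$ is the direct image of~$\Lambda_Z$ from $\Spa(L',S)$.
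\end{enumerate}
Then $T=0$.
\end{proposition}

\begin{proof}
Constructible sheaves, isomorphisms, and exact sequences on $\Spa(E,S)$ spread out over a dense open subscheme of~$X$ and can then be extended by zero. So by~(a) we may assume $X=\Spec E$. In~(b) we may replace $L'$ by its maximal separable subextension, which is Galois over~$E$.

Let $L'|L$ be a finite Galois extension of fields over~$S$, and let $Z$ be defined by elements of~$L$. Denote by $\Lambda(L'|L,Z)$ the quotient of~$\Lambda_Z$ on $\Spa(L,S)$ by the images of the free sheaves on $\Spa(L'',S)$ for $L\subsetneq L''\subseteq L'$. It is constructible. Its stalk at $\xi=(K,V)$ is~$\Lambda$ if $\xi\in Z$ and $K\otimes_LL'$ is a field, and is zero otherwise. If $L$ is finite over~$E$, we apply~$T$ to sheaves on $\Spa(L,S)$ by first taking the direct image.

\smallskip\noindent
\emph{Step 1. Let $L|E$ be finite and $L'|L$ Galois of $p$-power degree. If $T$ kills the sheaf $\Lambda_Z$ on $\Spa(L',S)$, then it kills $\cQ=\Lambda(L'|L,Z)$.}

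We use induction on $[L':L]$. Choose a cyclic subextension $L_1|L$ of degree~$p$, with Galois group generated by~$\sigma$. Let $\cP$ be the direct image of $\Lambda(L'|L_1,Z)$ on $\Spa(L,S)$. By induction $T(\cP)=0$. Since $\sigma$ extends to~$L'$, it acts on~$\cP$. Lemma~\ref{finite} gives the stalk at $\xi=(K,V)$. If $K\otimes_LL_1$ is split, $\cP_\xi$ is a free $\Lambda[\langle\sigma\rangle]$-module of rank at most one and $\cQ_\xi=0$. If $K\otimes_LL_1$ is a field, $\cP_\xi=\cQ_\xi$ with trivial action. Thus $\cQ$ is the quotient $\cP\otimes\Lambda(L_1|L,Z)$ of~$\cP$. Put $\rho=\sigma-1$ and $\bar\rho=(\sigma-1)^{p-1}$. Checking on stalks we obtain the exact Smith sequences
\[
0\to\bar\rho\cP\to\cP\to\rho\cP\oplus\cQ\to0,\qquad
0\to\rho\cP\to\cP\to\bar\rho\cP\oplus\cQ\to0.
\]
They yield
\[
T(\bar\rho\cP)[1]\cong T(\rho\cP)\oplus T(\cQ),\qquad
T(\rho\cP)[1]\cong T(\bar\rho\cP)\oplus T(\cQ).
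\]
So $T(\cQ)$ is a direct summand of $T(\rho\cP)[2n+1]$ for all $n\geq0$, and therefore vanishes.

\smallskip\noindent
\emph{Step 2. Let $\cF$ be constructible and let $\xi=(K,V)$ be a test point with $K$ separable algebraic over~$E$. There is a map $\cF\to\cG^\xi$ to a constructible sheaf with $T(\cG^\xi)=0$ which is injective on the stalk at~$\xi$.}

Put $M=\cF_\xi$. On $\Spa(K,S)$ we have the adjunction map from~$\cF$ to the skyscraper sheaf $\xi_*M:\cU\mapsto M^{\cU(\xi)}$. The neighborhoods of a test point $(K_1,V_1)$ of $\Spa(K,S)$ are cofinally the quasi-compact opens of $\Spa(K'',S)$ containing $V_1\cap K''$, with $K''\subseteq K_1$ finite separable over~$K$. Hence the stalk of $\xi_*M$ at this point is~$M$ if $K$ is separably closed in~$K_1$ and $\m_V\subseteq\m_{V_1}$, and is zero otherwise. In other words,
\[
\xi_*M=\colim M\otimes\Lambda(K'|K,Z(z_1,\dots,z_n)),
\]
where $K'|K$ runs through the finite Galois extensions and $\{z_j\}$ through the finite subsets of~$\m_V$. As $\cF$ is constructible, the adjunction map factors through one term and descends to a finite subextension~$L_0$ of $K|E$ containing the~$z_j$. We obtain a map
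\[
\cF|_{\Spa(L_0,S)}\to M\otimes\Lambda(L_0'|L_0,Z)
\]
which is bijective at~$\xi$, where $K\otimes_{L_0}L_0'=K'$.

Apply (b) to $L_0'$ and the~$z_j$ to obtain a Galois extension $L'|E$, and put $L=L'\cap K$ inside a separable closure of~$K$. The group $\Gal(L'|L)$ is a quotient of the absolute Galois group of~$K$, hence a $p$-group. Since $L\otimes_{L_0}L_0'$ is a subfield of~$L'$, the sheaf $\Lambda(L'|L,Z)$ is a quotient of the pullback of $\Lambda(L_0'|L_0,Z)$. Both have stalk~$\Lambda$ at~$\xi$. We take for~$\cG^\xi$ the direct image of $M\otimes\Lambda(L'|L,Z)$. It is killed by~$T$ by Step~1, and adjunction provides the map.

\smallskip\noindent
\emph{Step 3. Conclusion.}
Let $\mathcal N^\xi$ be the kernel of $\cF\to\cG^\xi$. We claim that finitely many of these kernels have zero intersection. Otherwise choose a nonzero germ of each finite intersection. By Lemma~\ref{criterion} their ultraproduct is a nonzero germ of~$\cF$, at some test point~$\zeta$, which lies in all~$\mathcal N^\xi$. But the stalk functor of~$\zeta$ is that of some~$\xi$ as in Step~2, a contradiction.

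So every constructible~$\cF$ embeds into a constructible sheaf killed by~$T$. If $\cF_1$ is the cokernel, then $T(\cF)\cong T(\cF_1)[-1]$. Iterating, we find $T(\cF)\cong T(\cF_n)[-n]$ for all~$n$, whence $T(\cF)=0$.
\end{proof}

\section{Cohomology of models}\label{models-sec}

\subsection{The center map}

Let $Y$ be a scheme, $\Sigma\subseteq\Gamma(Y,\cO_Y)$ a multiplicative set, and $X=Y[\Sigma^{-1}]$. The valuation ring of a test field is strictly henselian. Therefore $Y_1\mapsto\Spa(X\times_YY_1,Y_1)$ defines a morphism of sites
\[
c:\Spa(X,Y)_\tau\to Y_\et .
\]
A \emph{model} is a proper $Y$-scheme~$Y_\lambda$ with $Y_\lambda[\Sigma^{-1}]=X$ whose structure sheaf has no $\Sigma$-torsion. The models form a cofiltered system. Since $\Spa(X,Y)=\Spa(X,Y_\lambda)$, we have maps $c_\lambda$ to~$Y_{\lambda,\et}$. For a geometric point~$y$ of~$Y$ and a $p$-torsion sheaf~$\cF$, the \'etale proper base change theorem yields a spectral sequence
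\begin{equation}\label{ss}
E_2^{ab}=\colim_\lambda H^a(Y_\lambda\times_Yy,R^bc_{\lambda*}\cF)\Rightarrow(R^{a+b}c_*\cF)_y.
\end{equation}
The next lemma is a special case of Temkin's description of relative Riemann--Zariski spaces \cite{Tem11}. We include the short proof.

\begin{lemma}\label{RZ}
Let $(y_\lambda)$ be a compatible system of geometric points of the models and put $O=\colim\cO^{sh}_{Y_\lambda,y_\lambda}$. Then $(O[\Sigma^{-1}],O)$ is strongly henselian. With $\Gamma$ and $\xi=(K,V)$ as in Lemma~\ref{local}, we have $K=V[\Sigma^{-1}]$ and
\[
\colim(R^bc_{\lambda*}\cF)_{y_\lambda}=H^b(\Gamma,\cF_\xi).
\]
\end{lemma}

\begin{proof}
Let $O_0$ be the colimit of the Zariski local rings and $\m$ its maximal ideal. A finitely generated ideal of~$O_0$ that meets~$\Sigma$ is principal, as we can extend it to a model and blow it up. The ideal $J=\bigcap_{a\in\Sigma}a\m$ is stable under division by~$\Sigma$, so it is an ideal of $O_0[\Sigma^{-1}]$. Let $b\in O_0\smallsetminus J$, say $b\notin a\m$. The ideal $(a,b)$ is generated by $a$ or by~$b$, and in the first case $b/a$ is a unit. So $b$ divides~$a$. It follows that $O_0[\Sigma^{-1}]$ is local with maximal ideal~$J$, and that any two elements of $O_0\smallsetminus J$ generate a principal ideal. Hence $O_0/J$ is a valuation ring of $O_0[\Sigma^{-1}]/J$.

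The ring~$O$ is a strict henselization of~$O_0$. So $O/JO$ is a strictly henselian valuation ring with fraction field $O[\Sigma^{-1}]/JO$. The pair $(O,JO)$ is henselian, and this property depends only on the nonunital ring~$JO$ (see \cite{Stacks}, Tag~09XI). Thus $O[\Sigma^{-1}]$ is a henselian local ring. The formula follows from Lemmas~\ref{continuity} and~\ref{local}.
\end{proof}

\begin{corollary}\label{closedfiber}
Let $R$ be a henselian local ring, $\Sigma\subseteq R$ a multiplicative set, $Y$ a proper $R$-scheme, and $X=Y[\Sigma^{-1}]$. Consider the test points $(K,V)$ of $\Spa(X,R)$ such that $V$ dominates~$R$ and $K=V[\Sigma^{-1}]$. A map of $p$-torsion sheaves that is bijective at these points induces an isomorphism on cohomology.
\end{corollary}

\begin{proof}
By (\ref{ss}) and Lemmas~\ref{RZ} and~\ref{limit}, it induces an isomorphism on $Rc_*$ along the closed fiber of~$Y$. Now apply \'etale proper base change.
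\end{proof}

In view of (\ref{stalk}) we obtain the following principle.
\begin{equation}\label{ppoints}
\parbox{0.85\textwidth}{Let $g$ be a morphism which, locally on the target, is given by a localization of rings. If a map of bounded below complexes of $\Lambda$-modules is an isomorphism at all $p$-points, then so is its image under $Rg_*$.}
\end{equation}

\begin{corollary}\label{invertible}
Suppose that $p$ is invertible on~$Y$ and let $j:X_\et\to Y_\et$ be the natural map. Then $Rj_*\Lambda\cong Rc_*\Lambda$.
\end{corollary}

\begin{proof}
Compare (\ref{ss}) with the analogous spectral sequence for~$j$. By Lemmas~\ref{limit} and~\ref{RZ} it suffices to note that $H^b_\et(\Spec O[\Sigma^{-1}],\Lambda)=H^b(\Gamma,\Lambda)$.
\end{proof}

\begin{corollary}\label{cd}
Assume that we are in one of the following situations.
\begin{enumerate}
\item[(i)] $Y$ is a scheme over a valuation ring~$V_0$, the point~$y$ lies over the closed point, $\Sigma$ contains $V_0\smallsetminus\{0\}$, and the residue fields of~$X$ have transcendence degree at most~$\delta$ over $\Frac V_0$. Moreover, $p\in\m_{V_0}$ or $\Frac V_0$ is separably closed.
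\item[(ii)] $(A,A^+)$ is a localization at a test point with $A$ noetherian of dimension at most~$\delta$, $Y=\Spec A^+$, $y$ is the closed point, and $\Sigma\supseteq A^+\smallsetminus\m_A$.
\end{enumerate}
Then $(R^qc_*\cF)_y=0$ for every $p$-torsion sheaf~$\cF$ and $q>3\delta$. If $y$ has characteristic~$p$, this holds for $q>\delta$.
\end{corollary}

\begin{proof}
Let $(x,V)\in\Spa(X,Y)$ have center~$y$ and value group~$\Delta$. We claim that $V/\m_V$ has transcendence degree at most~$\delta$ over the residue field of the center, and that $\dim\Delta/p\Delta\le\delta$ if $p\notin\m_V$. In case~(i) this is Abhyankar's inequality for $V|V_0$. In case~(ii) the localization~$W$ of~$V$ at $A^+\smallsetminus\m_A$ dominates~$A$. We apply Abhyankar's inequalities to $W$ over~$A$ and to $V/\m_W$ over $A^+/\m_A$. If $p\notin\m_V$, we use in both cases that a separably closed field has divisible value group.

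Every point of a model is the center of some $(x,V)$, so $\dim Y_\lambda\times_Yy\le\delta$. Hence $E_2^{ab}=0$ for $a>2\delta$, and for $a>\delta$ in characteristic~$p$ (see \cite{SGA4}, Expos\'e~X, 4.3 and~5.2). The inertia groups~$\Gamma$ of Lemma~\ref{RZ} have cohomological $p$-dimension at most~$\delta$, and zero in characteristic~$p$. So Lemma~\ref{limit} gives $E_2^{ab}=0$ for $b>\delta$, respectively for $b>0$.
\end{proof}

\subsection{Nodal models of curves}

We use semistable reduction in the following form (see \cite{Tem10}, Theorem~1.5). Over a valuation ring with algebraically closed fraction field, every proper flat curve with smooth generic fiber is dominated by a proper nodal curve with the same generic fiber. Recall also that a nodal curve with smooth generic fiber over a valuation ring is normal.

\begin{proposition}\label{tube}
Let $(K,V)$ be a test field with $p\in\m_V$. Let $Y$ be a proper nodal curve over~$V$ with smooth generic fiber, and $\Sigma=V\smallsetminus\{0\}$. Then $\Lambda\to Rc_*\Lambda$ is an isomorphism along the closed fiber~$Y_s$.
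\end{proposition}

\begin{proof}
Assume first that $K$ is algebraically closed. By (\ref{ss}) and Lemmas~\ref{RZ} and~\ref{limit},
\[
(R^ac_*\Lambda)_y=\colim H^a(Y_\lambda\times_Yy,\Lambda),
\]
and we may restrict to nodal models. The map $Y_\lambda\to Y$ has connected fibers because $Y$ is normal. It is an isomorphism over the generic points of~$Y_s$, whose local rings are valuation rings. So $Y_{\lambda,s}\to Y_s$ is an isomorphism outside finitely many closed points~$y$, over which the reduced fiber is a connected curve~$D_y$. If $Y_s$ has $r_y$ branches at~$y$, then $D_y$ meets the remaining components in $r_y$ nodes. By flatness,
\[
0=\chi(\cO_{Y_{\lambda,s}})-\chi(\cO_{Y_s})=\sum_y\bigl(\chi(\cO_{D_y})-r_y+(r_y-1)\bigr)=-\sum_y\dim H^1(D_y,\cO_{D_y}).
\]
The Artin--Schreier sequence now shows $H^a(D_y,\Lambda)=0$ for $a>0$.

For general~$K$ put $R=\cO^{sh}_{Y,y}$ and $\mathcal W=\Spa(R\otimes_VK,R)$. This space is connected, and by Corollary~\ref{cd} it has no cohomology in degrees greater than~$1$. Let $\alpha\in H^1(\mathcal W,\Lambda)\subseteq H^1(\mathcal W_\et,\Lambda)$. The base change of~$\mathcal W$ to an algebraic extension $(K_1,V_1)$ is the corresponding space for $Y_{V_1}$, so it is connected. By the first case $\alpha$ dies over some finite Galois extension $K_1|K$. Hence it comes from a character $\psi:\Gal(K_1|K)\to\Lambda$.

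Let $W'$ be a strict henselization of~$Y$ at a generic point of~$Y_s$ specializing to~$y$, and choose a specialization map $R\to W'$. By Lemma~\ref{gauss}, $(\Frac W',W')$ is a test field in which $K$ is separably closed. The class~$\alpha$ vanishes at this test point of~$\mathcal W$, which forces $\psi=0$.
\end{proof}

\section{Proper base change}\label{proper-sec}

\subsection{The projective line over a test field}

Base change and constructibility will both follow from one comparison. Let $(K^*,V^*)$ be an ultraproduct of test fields $(K_i,V_i)$. Let $K$ be a subfield that is separably closed in~$K^*$, and put $V=V^*\cap K$. The pair $(K^*,V^*)$ is the filtered colimit of the pairs $(\prod_{i\in J}K_i,\prod_{i\in J}V_i)$ for $J\in\uu$. So every finitely presented object over $(K,V)$ gives rise to objects over $(K_i,V_i)$ for almost all~$i$, any two choices being almost everywhere isomorphic. We denote them by a subscript~$i$. For a constructible sheaf~$\cF$ on $\Spa(\P^1_K,V)$, Lemma~\ref{continuity} provides a map
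\begin{equation}\label{compmap}
R\Gamma(\Spa(\P^1_K,V),\cF)\to\prod\nolimits_\uu R\Gamma(\Spa(\P^1_{K_i},V_i),\cF_i).
\end{equation}

\begin{proposition}\label{curves}
The map \textup{(\ref{compmap})} is a quasi-isomorphism.
\end{proposition}

\begin{proof}
We may replace $K$ and the~$K_i$ by their perfect closures. If $L|K$ is a finite extension, then $L\otimes_KK^*$ is a field, so almost all~$L_i$ are fields. The cone $T(\cF)$ of (\ref{compmap}) is a bounded invariant, by Corollary~\ref{cd} for $Y=\P^1_V$ and $Y=\P^1_{V_i}$.

Consider first the sheaves supported over a closed point of~$\P^1_K$. For $L|K$ finite, the cohomology of~$\Lambda_Z$ on $\Spa(L,V)$ is~$\Lambda$ in degree~$0$ if all $|z_j|<1$ for the unique extension of~$V$, and is zero otherwise. The same alternative holds for almost all~$L_i$. So $T$ kills these sheaves by Proposition~\ref{devissage}, applied to the closed point. This proves condition~(a) of the same proposition for~$\P^1_K$.

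To check~(b), we may assume that $L|K(t)$ is Galois. By semistable reduction there is a finite Galois extension $(K',V')$ of $(K,V)$ such that $L'=LK'$ is the function field of a smooth proper curve~$C$ over~$K'$ with a nodal model~$Y$ over~$V'$ on which the~$z_j$ are morphisms to~$\P^1$. We take for~$\cG$ the direct image of~$\Lambda_Z$ under the finite morphism $C\to\P^1_K$. By Lemma~\ref{finite} we have to show that the analogue of (\ref{compmap}) for $R\Gamma(\Spa(C,V'),\Lambda_Z)$ is a quasi-isomorphism.

Let $Z_s\subseteq Y_s$ be the common zero locus of the~$z_j$. By Corollary~\ref{closedfiber}, applied to the strict henselizations of~$Y$, the restriction of $Rc_*\Lambda_Z$ to~$Y_s$ is $(Rc_*\Lambda)|_{Z_s}$. Let $\Phi$ be the cone of $\Lambda\to Rc_*\Lambda$ on~$Y_s$. If $p\in\m_V$, then $\Phi=0$ by Proposition~\ref{tube}. If $p\notin\m_V$, then $\Phi$ is supported at the nodes, by Corollary~\ref{invertible} and \'etale smooth base change. In both cases we get a distinguished triangle
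\[
R\Gamma(Z_{s,\et},\Lambda)\to R\Gamma(\Spa(C,V'),\Lambda_Z)\to\bigoplus_{y\in Z_s\text{ node of }Y_s}\Phi_y .
\]
For almost all~$i$, the curve~$Y_i$ is nodal and the nodes of its closed fiber correspond to those of~$Y_s$. Our triangle maps to the ultraproduct of the triangles for the~$Y_i$, compatibly with the direct sum decompositions. On the first term this is a quasi-isomorphism, by the base change and finiteness theorems for proper morphisms in \'etale cohomology, which hold for all torsion coefficients (see \cite{SGA4}, Expos\'es~XII and~XIV). This settles the case $p\in\m_V$.

If $p\notin\m_V$, first take $Z$ to be the whole space. Then the middle term is the \'etale cohomology of~$C$, so the map is a quasi-isomorphism on it by the same theorems. Hence it is one on each~$\Phi_y$, and the result follows for every~$Z$.
\end{proof}

\begin{corollary}\label{P1}
Theorem~\ref{thmA} holds for $f:\P^1_Y\to Y$.
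\end{corollary}

\begin{proof}
We may assume that $\cF$ is constructible. Let $\xi$ be an ultraproduct of test points $\xi_i=(K_i,V_i)$ of $\Spa(Y,S)$. Let $(A,A^+)$ be the localization at~$\xi$ and $(K,V)$ its valued residue field. We apply Corollary~\ref{closedfiber} to $\P^1_{A^+}$ and $\Sigma=A^+\smallsetminus\m_A$. For $b\in\m_A$ and $a\in\Sigma$, the element $b/a$ lies in the maximal ideal of~$A^+$. So $b$ maps to zero in each test field considered there. Consequently, restriction to the closed subscheme $\P^1_K\subseteq\P^1_A$ does not change the cohomology of~$\cF$. With (\ref{stalk}) and Proposition~\ref{curves} we obtain
\[
(R^qf_*\cF)_\xi\cong H^q(\Spa(\P^1_K,V),\cF)\cong\prod\nolimits_\uu H^q(\Spa(\P^1_{K_i},V_i),\cF).
\]
For a one-element index set this says that the stalk at any test point is the cohomology of the fiber. Applied to $f$ and~$f'$, this proves base change. For general index sets the formula then becomes the condition of Lemma~\ref{criterion}.
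\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}

The assertions are local, so let $Y$ and $S$ be affine. Then $X$ is a closed subscheme of a proper $Y$-scheme of finite presentation (see \cite{Stacks}, Tag~09ZR). By Lemma~\ref{finite} we may assume that $f$ is of finite presentation. Call such a morphism \emph{good} if both assertions of the theorem hold for all of its base changes. Goodness is Zariski local on the target and stable under composition. Closed immersions of finite presentation and $\P^1$-bundles are good.

Suppose that $\pi:X_1\to X$ is good and surjective on points with values in any field, and that $f\pi$ is good. We claim that $f$ is good. For $\cF\in D^{\ge0}$ let $T(\cF)$ be the cone of the base change map. For the second assertion assume that $\cF$ has constructible cohomology, and let $T(\cF)$ instead be the cone of $(Rf_*\cF)_\xi\to\prod_\uu(Rf_*\cF)_{\xi_i}$. In both cases $T(\cF)\in D^{\ge-1}$ and $T(R\pi_*\pi^*\cF)=0$. Every test point lifts along~$\pi$, so the cone~$\cF_1$ of $\cF\to R\pi_*\pi^*\cF$ lies in $D^{\ge0}$ again. Iterating $T(\cF)\cong T(\cF_1)[-1]$ gives $T(\cF)=0$. The hypotheses on~$\pi$ are stable under base change, so the claim follows.

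The blowup of $\P^n_Y$ in a coordinate point is a $\P^1$-bundle over $\P^{n-1}_Y$ and a closed subscheme of $\P^{n-1}\times\P^n_Y$. By the claim and induction on~$n$, the morphism $\P^n_Y\to Y$ is good. Hence projective morphisms of finite presentation are good. Finally, $f$ is the base change of a proper morphism to a noetherian affine scheme. For the latter, Chow's lemma and noetherian induction provide a morphism~$\pi$, surjective on field-valued points, such that $\pi$ and $f\pi$ are projective. \qed

\section{Smooth base change}\label{smooth-sec}

Besides smooth morphisms we treat nodal curves, which are needed in Section~\ref{finite-sec}. By a \emph{conic} over~$Y$ we mean the curve $uv=aw^2$ in~$\P^2_Y$ for some $a\in\Gamma(Y,\cO_Y)$.

\begin{lemma}\label{conic}
Let $f:X\to Y$ be the projective line or a conic and let $\cF$ be a $\Lambda$-module on $\Spa(Y,S)$. Then $\cF\to Rf_*f^*\cF$ is an isomorphism at all $p$-points. If $X=\P^1_Y$ and $p$ is invertible on~$S$, the Chern class of $\cO(1)$ induces an isomorphism $\cF\oplus\cF(-1)[-2]\cong Rf_*f^*\cF$.
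\end{lemma}

\begin{proof}
By Theorem~\ref{thmA} we may assume that the base is $\Spa(K,V)$ for a test field and compare global sections. A conic over~$K$ is $\P^1_K$ or the union of two copies of it meeting in a rational point. So by Lemma~\ref{finite} it suffices to treat~$\P^1_K$. We may take $\cF$ constructible, and the cone of the map is then a bounded invariant on $\Spa(K,V)$. By Proposition~\ref{devissage} and Lemma~\ref{finite}, after replacing $K$ by a finite extension, we may assume $\cF=\Lambda_Z$. The set~$Z$ is empty or contains the closed point, so Corollary~\ref{closedfiber} reduces us to $\cF=\Lambda$.

If $p\in\m_V$, Proposition~\ref{tube} identifies the cohomology with that of~$\P^1$ over $V/\m_V$, which is $\Lambda$ in degree~$0$. Otherwise Corollary~\ref{invertible} identifies it with the \'etale cohomology of~$\P^1_K$.
\end{proof}

For morphisms $f:X\to Y$ and $g:Y'\to Y$ of $S$-schemes we denote by $\Phi(\cF)$ the cone of $f^*Rg_*\cF\to Rg'_*f'^*\cF$.

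\begin{proposition}\label{acyclic}
Let $f$ be a nodal curve and let $Y'=\Spec L$ for a field~$L$. Then $\Phi(\cF)$ vanishes at all $p$-points. If $X=\P^1_Y$, it vanishes everywhere.
\end{proposition}

\begin{proof}
\emph{Step 1. Reduction to $Y=\Spec W$ for a valuation ring~$W$ of~$L$.}
We may assume $Y$ affine. Let $Y_\lambda$ run through the closures of the images of all $Y$-morphisms $\Spec L\to\P^n_Y$. They form a cofiltered system. Write $g_\lambda:\Spec L\to Y_\lambda$, and let $f_\lambda$ and $g'_\lambda$ be the base changes of $f$ and~$g_\lambda$. By Theorem~\ref{thmA}, the stalk of the base change map at a test point $\xi=(K,V)$ is obtained, for every~$\lambda$, by applying $R\Gamma(\Spa(Y_\lambda\times_Y\Spec K,V),-)$ to
\[
f_\lambda^*Rg_{\lambda*}\cF\to Rg'_{\lambda*}f'^*\cF .
\]
By Lemma~\ref{limit} and the hypercohomology spectral sequences, it suffices to show that these maps induce isomorphisms on the colimits of stalks at compatible systems of test points. If $\xi$ is a $p$-point, only systems of $p$-points have to be considered, because Corollary~\ref{closedfiber} allows us to tensor both sides with $\Lambda_{Z(p)}$. The colimit of the local rings of the~$Y_\lambda$ along a compatible system is a valuation ring~$W$ of~$L$. By (\ref{stalk}) and Lemma~\ref{continuity}, the colimit in question is a stalk of the base change map over $\Spec W$. From now on $Y=\Spec W$.

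\smallskip\noindent
\emph{Step 2. The complex $\Phi(\cF)$ vanishes at every test point~$\xi$ supported at a generic point of a fiber.}
Let $(A,A^+)$ and $(A',A'^+)$ be the localizations at $f(\xi)$ and~$\xi$. All four rings are henselian valuation rings. Put $L_1=\Frac A$ and $L_2=\Frac A'$. By Lemma~\ref{gauss}, $A$ and $A'$ have the same value group and $L_1$ is separably closed in~$L_2$. By (\ref{stalk}) and Lemma~\ref{local}, applied to $(L_1,A^+)$ and $(L_2,A'^+)$, the base change map at~$\xi$ is
\[
H^q(\Gamma_1,\cF_{\widetilde L_1})\to H^q(\Gamma_2,\cF_{\widetilde L_2}).
\]

Suppose that $\xi$ is a $p$-point. The value groups of $A^+$ and $A'^+$ are extensions of the value group of~$A$ by groups divisible by all $\ell\ne p$. So the map of tame Galois groups $\Gamma_2\to\Gamma_1$ is bijective. The map of absolute Galois groups is surjective, hence so is the map of wild inertia groups. Thus $\widetilde L_1$ is separably closed in~$\widetilde L_2$, and the two stalks of~$\cF$ agree.

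If $\xi$ is not a $p$-point, the fields~$\widetilde L_i$ are separably closed, so again the stalks agree. The rings $A$ and $A'$ are now strictly henselian with the same value group. So the kernel of the surjection $\Gamma_2\to\Gamma_1$ lies in the wild inertia group of~$A'$, whose order is prime to~$p$. In both cases the map is bijective.

\smallskip\noindent
\emph{Step 3. The projective line and conics.}
Let $\xi=(K,V)$ be a test point, assumed to be a $p$-point in the case of a conic. The complex $Rf_*\Phi(\cF)$ is the cone of
\[
Rf_*f^*Rg_*\cF\to Rg_*Rf'_*f'^*\cF .
\]
It vanishes at $f(\xi)$ by Lemma~\ref{conic}: for a $p$-point we use (\ref{ppoints}), and otherwise we restrict to $S[1/p]$. By Theorem~\ref{thmA}, $R\Gamma(\Spa(X_K,V),\Phi(\cF))=0$.

By Step~2 the cohomology sheaves of $\Phi(\cF)$ on this fiber vanish over the generic points of~$X_K$. They are therefore direct sums of sheaves supported on the local spaces $\Spa(k(x),V)$ for closed points $x\in X_K$. These have no higher cohomology, and their global sections are their stalks at the closed points. So all these stalks vanish. One of them is the stalk at~$\xi$, which is a $K$-rational point of~$X_K$.

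\smallskip\noindent
\emph{Step 4. General nodal curves.}
Let $\xi$ be a $p$-point. Near a smooth point $X$ is \'etale over~$\P^1_Y$, so we may assume that $\xi$ is supported at a node. Replace $(Y,S)$ by the localization $(W,W^+)$ at $f(\xi)$ and $L$ by $\Frac W$. The node is then rational, because nodes have separable residue fields. There is a finite \'etale local extension $W_1|W$ over which the henselization of~$X$ at the node is that of a conic (see \cite{Stacks}, Tag~0CBY). By Step~3 and Lemma~\ref{finite}, $\Phi(\cF)_\xi=0$ whenever $\cF$ is a direct image from $\Spa(\Frac W_1,W^+)$. By Corollary~\ref{cd}\,(i), the rule $\cF\mapsto\Phi(\cF)_\xi$ is a bounded invariant on $\Spa(L,W^+)$. It vanishes by Proposition~\ref{devissage}, since in~(b) we may choose the normal extension to contain $\Frac W_1$. The case of arbitrary~$\cF$ follows by passing to colimits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
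If $f$ is \'etale, then $\Spa(X,S)$ is an object of $\Spa(Y,S)_\tau$ and the assertion is formal. Zariski locally, a smooth morphism is \'etale over an affine space. So it suffices to treat $X=\P^1_Y$ for all~$Y$. By localization and the spectral sequence of a finite affine cover, we may assume that $S$, $Y$, and~$Y'$ are affine. By Lemma~\ref{continuity} we may assume that $\cF$ is constructible, and then that the schemes are noetherian.

We prove $\Phi=0$ for all sheaves by noetherian induction on~$Y'$. Let $\eta:\Spec L\to Y'$ be a generic point. Proposition~\ref{acyclic}, applied to $\eta$ and to~$g\eta$, shows $\Phi(R\eta_*\eta^*\cF)=0$. The cohomology sheaves of the cone of $\cF\to R\eta_*\eta^*\cF$ vanish over~$\eta$. They are therefore filtered unions of sheaves supported over proper closed subsets of~$Y'$. For these $\Phi$ vanishes by induction and Lemma~\ref{finite}.
\end{proof}

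\section{Finiteness}\label{finite-sec}

\subsection{Towers of nodal curves}

By a \emph{nodal tower} we mean a sequence of integral schemes $P=P_d\to\dots\to P_0$ in which $P_0$ is the spectrum of a field or of a Dedekind ring and each map is a nodal curve with smooth generic fiber.

\begin{lemma}\label{tower}
Let $\eta$ be the inclusion of the generic point of a nodal tower~$P$. Then $\Lambda\to R\eta_*\Lambda$ is an isomorphism at all $p$-points of $\Spa(P,\Z)$.
\end{lemma}

\begin{proof}
Consider first a regular scheme of dimension at most one. If $(A,A^+)$ is its localization at a $p$-point, then $A$ is a field or a discrete valuation ring. So $(\Frac A,A^+)$ is strongly henselian, and the assertion follows from Lemma~\ref{local}. This applies to~$P_0$ and to the generic fiber~$C$ of $P_d\to P_{d-1}$. Let $\iota:C\to P_d$ be the inclusion. By (\ref{ppoints}), $R\iota_*\Lambda\to R\eta_*\Lambda$ is an isomorphism at $p$-points. So is $\Lambda\to R\iota_*\Lambda$, by Proposition~\ref{acyclic} and induction on~$d$.
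\end{proof}

We need de Jong's theorem on Galois alterations (see \cite{dJ}, Theorem~5.9). Let $P'\to B'$ be a projective dominant morphism of integral excellent schemes with geometrically irreducible generic fiber, equivariant for a finite group~$G$. Then there are alterations $P\to P'$ and $P_0\to B'$, equivariant for a finite group~$G'$ surjecting onto~$G$, with the following properties. There is a compatible morphism $P\to P_0$ which is a composite of projective nodal curves with smooth geometrically connected generic fibers, and $k(P)^{G'}$ is purely inseparable over $k(P')^G$.

\begin{lemma}\label{alteration}
Let $Y$ be an integral affine scheme of finite type over a field or an excellent Dedekind ring. Let $L|k(Y)$ be finite separable and $z_1,\dots,z_n\in L$. Then there is an alteration $\pi:Y'\to Y$ such that $Y'$ is open in a nodal tower, $k(Y')$ contains~$L$ and is normal over $k(Y)$, and the~$z_j$ are morphisms $Y'\to\P^1$.
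\end{lemma}

\begin{proof}
We may assume that $Y$ dominates the base~$B$ and that $L|k(Y)$ is Galois with group~$G$. Let $\overline Y$ be a projective closure of~$Y$ over~$B$. Choose a normal projective $G$-scheme $P'\to\overline Y$ with function field~$L$ on which all conjugates of the~$z_j$ are morphisms to~$\P^1$. Let $B'$ be the normalization of~$B$ in~$L$. Apply de Jong's theorem to $P'\to B'$, make a base change to the normalization of~$P_0$, and let $Y'$ be the preimage of~$Y$ in~$P$. The field $k(Y')$ is Galois over a purely inseparable extension of $k(Y)$, hence normal over $k(Y)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmC}}

As before we may assume that $S$, $Y$, and~$X$ are affine. Then $X$ is the complement of a hyperplane section in a projective $Y$-scheme. By Theorem~\ref{thmA} it remains to treat an open immersion
\[
j:U=Y[1/h]\to Y
\]
with $Y$ affine. By noetherian induction and Lemma~\ref{finite}, we may assume that $Y$ is integral, that $h\neq0$, and that the theorem holds for sheaves vanishing over the generic point.

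By (\ref{stalk}) and Corollary~\ref{cd}\,(ii) there is an~$N$ with $R^qj_*=0$ for $q>N$. Let $D^b$ be the bounded derived category of $\Lambda$-modules on $\Spa(Y,S)$ and $D^b_c$ the thick subcategory of complexes with constructible cohomology. Let $T(\cF)$ be the image of $Rj_*\cF$ in $D^b/D^b_c$. This is a bounded invariant. Indeed, a morphism $T(\cF)\to T(\cG)[-n]$ is represented by a diagram $Rj_*\cF\to\mathcal C\leftarrow Rj_*\cG[-n]$ in which the second map has constructible cone. For $n\ge N+2$ the truncation $\tau_{\le N}\mathcal C$ is therefore constructible, and the first map factors through it.

We have to show $T=0$, and only condition~(b) of Proposition~\ref{devissage} remains to be checked. Given $L$ and the~$z_j$, choose $\pi:Y'\to Y$ as in Lemma~\ref{alteration}. Let $j':U'\to Y'$ and $\pi_U:U'\to U$ be the base changes of $j$ and~$\pi$.

We claim that the sheaves $R^qj'_*\Lambda$ are constructible. Let $\eta'$ be the inclusion of the generic point into~$U'$. By Lemma~\ref{tower} and (\ref{ppoints}), both the composite and the second map in
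\[
\Lambda\to Rj'_*\Lambda\to Rj'_*R\eta'_*\Lambda
\]
are isomorphisms at all $p$-points, hence so is the first. (The localization at a test point does not depend on~$S$.) Over $S[1/p]$, Corollary~\ref{invertible} identifies $R^qj'_*\Lambda$ with the pullback of the corresponding \'etale sheaf on $Y'[1/p]$. The latter is constructible by Deligne's finiteness theorem for schemes of finite type over a regular base of dimension at most one (see \cite{Del}, Th\'eor\`eme~1.1). An ultraproduct is a $p$-point if and only if almost all of its factors are. So the claim follows from Lemma~\ref{criterion}.

The map $R^qj'_*\Lambda\to R^qj'_*\Lambda_Z$ is bijective at the points of~$Z$. This follows from Corollary~\ref{closedfiber}, since at such a point the~$z_j$ lie in the maximal ideal of~$A^+$. The target vanishes outside~$Z$. Hence it is constructible as well. By Theorem~\ref{thmA}, the complex
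\[
Rj_*R\pi_{U*}\Lambda_Z=R\pi_*Rj'_*\Lambda_Z
\]
has constructible cohomology. By the same theorem, the sheaves $R^q\pi_{U*}\Lambda_Z$ are constructible, and for $q>0$ they vanish over the generic point. So $T$ kills them for $q>0$. It follows that $T$ also kills $\cG=\pi_{U*}\Lambda_Z$, which is the sheaf required in~(b). \qed

\begin{proof}[Proof of Corollary~\ref{corD}]
We treat each primary component of~$\cF$ separately. By Proposition~\ref{comparison} we may compute its cohomology on the $\tau$-site for the corresponding prime~$p$. Let $f$ be the structure morphism of~$X$.

(i) The group in question is the stalk of $R^qf_*\cF$ at the test point $(K,V)$, and it is finite by Theorem~\ref{thmC}. To prove invariance under an extension $(K',V')$, we may assume that both fields are algebraically closed. Then $K'$ is a filtered colimit of smooth $K$-algebras. By Theorem~\ref{thmB} and Lemma~\ref{continuity}, $Rf_*\cF$ commutes with pullback along $\Spa(K',V)\to\Spa(K,V)$. Now take the stalk at $(K',V')$.

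(ii) By Theorem~\ref{thmC} it suffices to show that a constructible $\Lambda$-module~$\cG$ on $\Spa(\Z,\Z)$ has finite cohomology groups. Consider $c:\Spa(\Z,\Z)_\tau\to(\Spec\Z)_\et$. By Lemma~\ref{local} the stalks of $c_*\cG$ are the stalks of~$\cG$ at trivial valuations, so $c_*$ is exact. For a basic object $\cU\subseteq\Spa(U,\Z)$ we have $c_*\Lambda[\cU]=\Lambda[U_0]$, where $U_0\subseteq U$ is the open set of points whose trivial valuation lies in~$\cU$. Hence $c_*\cG$ is a constructible \'etale sheaf on $\Spec\Z$. Its cohomology groups are finite (see \cite{Mil}, Chapter~II, \S3).
\end{proof}

\begin{thebibliography}{MRS26}

\bibitem[BM21]{BM} B.~Bhatt and A.~Mathew, \emph{The arc-topology}, Duke Math. J. 170 (2021), 1899--1988.

\bibitem[Bre72]{Bre} G.~E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem[Del77]{Del} P.~Deligne, \emph{Th\'eor\`emes de finitude en cohomologie $\ell$-adique}, in: Cohomologie \'etale (SGA~$4\frac12$), Lecture Notes in Math. 569, Springer, 1977.

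\bibitem[dJ97]{dJ} A.~J. de~Jong, \emph{Families of curves and alterations}, Ann. Inst. Fourier 47 (1997), 599--621.

\bibitem[HaS23]{HaSch} D.~Hansen and P.~Scholze, \emph{Relative perversity}, Comm. Amer. Math. Soc. 3 (2023), 631--668.

\bibitem[H\"ub19]{HueCurves} K.~H\"ubner, \emph{Tame and strongly \'etale cohomology of curves}, arXiv:1911.05595.

\bibitem[H\"ub21]{HueAd} K.~H\"ubner, \emph{The adic tame site}, Doc. Math. 26 (2021), 873--945.

\bibitem[H\"ub25]{HuePBC} K.~H\"ubner, \emph{Tame proper base change for discretely ringed adic spaces}, arXiv:2503.13312.

\bibitem[HS21]{HS} K.~H\"ubner and A.~Schmidt, \emph{The tame site of a scheme}, Invent. Math. 223 (2021), 379--443.

\bibitem[Kou24]{Kou} A.~Koubaa, \emph{Purity in the tame cohomology}, arXiv:2408.02542.

\bibitem[Mak87]{Mak} M.~Makkai, \emph{Stone duality for first order logic}, Adv. Math. 65 (1987), 97--170.

\bibitem[MRS26]{MRS} A.~Merici, K.~R\"ulling, and S.~Saito, \emph{A construction of tame sheaves and tame de Rham--Witt cohomology}, arXiv:2605.20858.

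\bibitem[Mil06]{Mil} J.~S. Milne, \emph{Arithmetic duality theorems}, second edition, BookSurge, 2006.

\bibitem[SGA4]{SGA4} M.~Artin, A.~Grothendieck, and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Lecture Notes in Math. 269, 270, 305, Springer, 1972--1973.

\bibitem[Sta]{Stacks} The Stacks Project Authors, \emph{The Stacks Project}, \url{https://stacks.math.columbia.edu}.

\bibitem[Tem10]{Tem10} M.~Temkin, \emph{Stable modification of relative curves}, J. Algebraic Geom. 19 (2010), 603--677.

\bibitem[Tem11]{Tem11} M.~Temkin, \emph{Relative Riemann--Zariski spaces}, Israel J. Math. 185 (2011), 1--42.

\end{thebibliography}

\end{document}
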